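\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vac}{\mathrm{vac}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Pt}{P^{\mathrm{term}}}
\newcommand{\Pc}{P^{\mathrm{cl}}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\acc}{\mathrm{acc}}

\title{Quantum speedups for testing monotonicity are only polynomial:\\ a lower bound of almost $n^{3/20}$ queries}
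\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\Omega(n^{3/20}/\log^4 n)$ quantum queries are needed to test whether a Boolean function $f\colon\{0,1\}^n\to\{0,1\}$ is monotone or at constant distance from monotone. The bound holds for adaptive algorithms with two-sided error. Since $\tilde O(\sqrt n)$ classical queries suffice, the quantum speedup for monotonicity testing is at most polynomial.
\end{abstract}

\section{Introduction}

Monotonicity is one of the central problems of property testing. Goldreich et al.\ \cite{GGL} showed that $O(n/\eps)$ queries distinguish monotone functions $f\colon\{0,1\}^n\to\{0,1\}$ from functions that are $\eps$-far from monotone. After improvements in \cite{CS,CST}, Khot, Minzer and Safra \cite{KMS} reached $\tilde O(\sqrt n/\eps^2)$ with a non-adaptive tester. A nearly matching lower bound for non-adaptive testers was given in \cite{CDST}.

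\paragraph{The role of the query model.}
Can a stronger kind of access make the problem exponentially easier? For halfspaces it can: Chen, Servedio, Tan and Waingarten \cite{CSTW} showed that adaptivity lowers the cost from almost $\sqrt n$ queries to $\mathrm{polylog}(n)$. They asked whether adaptivity also helps for general functions. At constant distance the answer is now known to be essentially no. The adaptive lower bound rose from $\tilde\Omega(n^{1/4})$ \cite{BB16} to $\tilde\Omega(n^{1/3})$ \cite{CWX}, and then to $\Omega(n^{1/2-c})$ for every $c>0$ \cite{CCCPS}.

Quantum queries do help. Belovs and Blais \cite{BB15} gave a tester that makes $O(n^{1/4}\eps^{-1/2}\log n)$ of them. We know of no published lower bound in this model that grows with $n$, and the recent comparison of access models in \cite[Table~1]{Naik} leaves that entry blank. Our main result is a polynomial lower bound.

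\begin{theorem}[Main]\label{thm:main}
There is an absolute constant $\eps_0>0$ with the following property. Suppose that a quantum algorithm with query access to $f\colon\{0,1\}^n\to\{0,1\}$
\begin{itemize}
\item accepts with probability at least $2/3$ when $f$ is monotone, and
\item rejects with probability at least $2/3$ when $f$ is $\eps_0$-far from monotone.
\end{itemize}
Then it makes $\Omega(n^{3/20}/\log^4 n)$ queries.
\end{theorem}

Up to logarithmic factors, the classical complexity at distance $\eps_0$ is therefore at most the quantum complexity raised to the power $10/3$. We do not determine the quantum exponent: it lies between $3/20$ and $1/4$.

\subsection{A very high-level overview of the proof}

We first reduce to functions of $m\approx\sqrt n$ variables that are nontrivial on only two adjacent layers. For these we prove a lower bound of $\tilde\Omega(m^{3/10})$.

The hard functions have two levels. An input selects a \emph{parent}, which is a random up-set, and then one of that parent's \emph{leaves}, which are random down-sets. Each leaf has a random bit $b$. In the monotone case the value on the leaf is $b$. In the other case it is $b\oplus x_\sigma$, where $\sigma$ is a secret variable private to the leaf.

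The two cases are linked by a path of distributions. We keep the random function in superposition and construct an operator $G$ that moves this superposition along the path without touching the algorithm. We then show that $G$ almost commutes with a query, on all states that $q$ queries can reach. The error is $\tilde O(q^{2/3}/\sqrt m)$ per query, so the total advantage is $\tilde O(q^{5/3}/\sqrt m)$.

\subsection{A more detailed overview of the proof and why it works}

This subsection is motivation only, and the proofs do not rely on it.

\paragraph{The construction.}
The classical lower bound of \cite{CCCPS} uses one secret for all leaves. That variable has constant influence and is exposed by Fourier sampling, so we use private secrets.

There is a second quantum threat. An algorithm can hold a superposition over all points that satisfy an unknown term. In the manner of \cite{AM}, it can then learn about $\sqrt m$ variables outside the term with each further query. To prevent this, every parent and every leaf is the conjunction of a term with a large random CNF.

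In the Fourier basis of the random function, a successful query marks zeros of the query point in the term, and marks ones of the query point in a few clauses. A variable marked in both places indicates that queries have disagreed on it. We use this overlap to define the \emph{load} of a parent or leaf. The sum of the squared loads after $q$ queries is $\tilde O(q^2)$ (Lemma~\ref{lem:reach}).

\paragraph{The operator.}
To give a leaf the secret $v$, the operator $G$ must flip $b$ exactly when the earlier queries to that leaf had $x_v=1$. So it must read $x_v$ from the random function. Inserting $v$ into the leaf's term tests whether all those queries had $x_v=0$. Inserting $v$ into the parent's term tests whether all queries to the parent had $x_v=1$.

If a leaf has load at most $\beta$, its queries agree on all but $\tilde O(\beta^2)$ variables. The first test then suffices, at an error of $\tilde O(\beta/\sqrt m)$ per query. For heavier leaves we use both tests and discard the secrets that pass neither. There are only $\tilde O(q^2/\beta^2)$ heavy leaves, and they cost $\tilde O(q^2/(\beta^2\sqrt m))$ per query. The choice $\beta\approx q^{2/3}$ balances the two errors.

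\subsection{Relation to previous work}

Talagrand's random DNFs \cite{Tal} were brought to adaptive monotonicity lower bounds in \cite{BB16}. Our two-level structure with private secrets comes from \cite{CWX}, and the use of random constants in the monotone case from \cite{CCCPS}. Two-layer functions appear in relative-error testing \cite{CDH}. Our reduction to them is a variant of Talagrand's construction. An OR of many rarely satisfied CNFs is the dual of the form used by Ajtai and Linial \cite{AL}.

The analysis is an infinitesimal version of the adversary method with negative weights \cite{Amb,HLS}. Viewing the Fourier basis of the input as a record of the queries is Zhandry's idea \cite{Zha}. What is new here is the use of clauses to measure what has been learned about a term, and the load-dependent operator $G$.

Monotonicity testing from copies of a quantum example state is studied in \cite{CNS,Naik}. That model is weaker, and its lower bounds do not apply to queries.

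\subsection{Organization}

Section~\ref{sec:back} gives background and Section~\ref{sec:hard} defines the hard functions. Section~\ref{sec:cell} proves structural results about a single parent or leaf, and Section~\ref{sec:many} gives tools for handling all of them at once. Section~\ref{sec:main} constructs $G$ and proves Theorem~\ref{thm:main}.

\section{Background}\label{sec:back}

We identify a string $x$ with its set of ones and write $\bar x$ for the complement. A \emph{violated edge} of $f$ is a pair $(x,x\cup\{v\})$ with values $(1,0)$. We write $\dist(f,\textsc{Mono})$ for the least fraction of values that must be changed to make $f$ monotone. It is at most $1/2$, and at least $2^{-n}$ times the size of any set of vertex-disjoint violated edges.

The symbol $\lesssim$ hides absolute constants, and $n$ is sufficiently large. We fix
\[
m=3\lfloor \sqrt n/3\rfloor,\quad k=2m/3,\quad \mu=\lceil\ln^2m\rceil,\quad p=1/\mu,\quad L=4\mu,\quad \eta=e^{-\mu/10}.
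\]
Note that $\eta$ is smaller than every inverse polynomial in $m$.

\subsection{Quantum queries}

A query to $g$ multiplies the basis state $\ket x$ of the query register by $(-1)^{g(x)}$ and fixes one extra basis state $\ket\star$. This is equivalent to the usual bit oracle. A $q$-query algorithm alternates $q$ queries with fixed unitaries and ends with a projective measurement.

\subsection{Random sets and their Fourier basis}

\begin{fact}\label{fact:tail}
If $\mathbf B$ is binomial with mean $a$ and $\Delta>0$, then each of the events $\sqrt{\mathbf B}\ge\sqrt a+\Delta$ and $\sqrt{\mathbf B}\le\sqrt a-\Delta$ has probability at most $e^{-\Delta^2}$.
\end{fact}

This follows from the Chernoff bound and the inequality $u\ln(u/a)-u+a\ge(\sqrt u-\sqrt a)^2$.

A \emph{$\kappa$-random} subset of $[m]$ contains each element independently with probability $\kappa$. The $L^2$ space of such a set has the orthonormal basis $\chi_S=\prod_{v\in S}\chi_v$, for $S\subseteq[m]$. Here $\chi_v$ equals $\sqrt{\kappa/(1-\kappa)}$ if $v$ is absent and $-\sqrt{(1-\kappa)/\kappa}$ if $v$ is present. We call $S$ the \emph{label}, and write $\one[\cdots]$ for the projection onto the basis vectors whose labels satisfy a given condition.

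Let $\Pi_Y$ be multiplication by the indicator that the random set avoids $Y$. It acts trivially on coordinates outside $Y$. On the coordinates in $Y$ it projects onto the unit vector $\bigotimes_{v\in Y}(\sqrt{1-\kappa}\,\chi_\emptyset+\sqrt\kappa\,\chi_v)$. The squared amplitudes of this vector are the law of a $\kappa$-random subset of $Y$.

\begin{lemma}\label{lem:resample}
For all $Y,S^*\subseteq[m]$, $t\ge0$ and $\Delta>0$,
\[
\Big\|\one\big[\sqrt{|S\cap S^*|}>t+\Delta\big]\;\Pi_Y\;\one\big[\sqrt{|S\cap S^*|}\le t\big]\Big\|^2\le e^{-\Delta^2/4}.
\]
\end{lemma}
\begin{proof}
The operator preserves $S\setminus Y$, so fix this set and let $j=|(S\setminus Y)\cap S^*|$. We may assume $j\le t^2$. The squared norm is then $\Pr[\mathbf B>(t+\Delta)^2-j]\cdot\Pr[\mathbf B\le t^2-j]$ for a binomial variable $\mathbf B$. The square roots of the two thresholds differ by at least $\Delta$. By Fact~\ref{fact:tail}, one of the two factors is at most $e^{-\Delta^2/4}$.
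\end{proof}

\section{The hard functions}\label{sec:hard}

\subsection{Two layers suffice}

Call $g\colon\{0,1\}^m\to\{0,1\}$ a \emph{two-layer function} if $g(z)=0$ for $|z|<k$ and $g(z)=1$ for $|z|>k+1$.

\begin{lemma}\label{lem:embed}
There is a random map $g\mapsto f_g$ from two-layer functions to Boolean functions on $\{0,1\}^n$, whose randomness does not depend on $g$, such that:
\begin{enumerate}
\item[(a)] a query to $f_g$ can be simulated with one query to $g$;
\item[(b)] if $g$ is monotone then so is $f_g$;
\item[(c)] if $\cM$ is a set of vertex-disjoint violated edges of $g$, then $\mathbf E\,\dist(f_g,\textsc{Mono})\gtrsim|\cM|/\binom mk$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tau=2^{-m}\sum_{j\ge k}\binom mj$. This is exponentially small. Each term is at most half the previous one, so $\tau\le 2^{1-m}\binom mk$. Draw $t=\lfloor e^{-5}/(2\tau)\rfloor$ independent uniform maps $\iota_j\colon[m]\to[n]$, and put $x^{(j)}=(x_{\iota_j(1)},\dots,x_{\iota_j(m)})$. Say that block $j$ is \emph{lit} at $x$ if $|x^{(j)}|\ge k$. Define $f_g(x)$ to be $0$ if no block is lit, $g(x^{(j)})$ if only block $j$ is lit, and $1$ otherwise.

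For (a), compute the required query (or $\star$) into an ancilla, make it, uncompute, and apply the known sign if at least two blocks are lit. Part (b) holds because the set of lit blocks grows with $x$.

For (c), note that $m\le\sqrt n$. So if $||x|-n/2|\le2\sqrt n$, then $x^{(j)}$ takes each value with probability between $e^{-5}2^{-m}$ and $e^{5}2^{-m}$. Fix $x$ with $||x|-n/2|\le\sqrt n$; at least $3/4$ of all points qualify. Fix also a block $j$ and an edge $(z,z\cup\{v\})\in\cM$. Consider the event that
\begin{itemize}
\item $x^{(j)}=z$,
\item $v$ is the only preimage of $\iota_j(v)$ under $\iota_j$, and
\item no other block is lit at $x'=x\cup\{\iota_j(v)\}$.
\end{itemize}
By union bounds, the second and third conditions each hold with probability at least $1/2$ given the earlier ones. So the event has probability at least $e^{-5}2^{-m}/4$.

On this event $(x,x')$ is a violated edge of $f_g$. Either endpoint determines $j$ as its only lit block, then the edge of $\cM$, and then the other endpoint. Hence the edges obtained in this way are distinct and vertex-disjoint. Their expected number is $\gtrsim 2^n\,t\,|\cM|\,2^{-m}\gtrsim2^n|\cM|/\binom mk$.
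\end{proof}

\subsection{Cells, parents and leaves}

\begin{definition}
Let $w\in\{k,\,m-k-1\}$ and $N=\lfloor\mu(1-p)^{-w}\rfloor$. A random \emph{cell of rank $w$} consists of a $\frac12$-random set $T$ (the term) and $p$-random sets $C_1,\dots,C_N$ (the clauses), all independent. It \emph{accepts} $y\subseteq[m]$ if $T\subseteq y$ and $y$ meets every $C_r$.
\end{definition}

We only apply such a cell to sets with $|y|\in\{w,w+1\}$. Let $\rho=(1-p)^{|y|}$. Then
\[
\mu-2\le N\rho\le\mu\qquad\text{and}\qquad\rho\le e^{-m/(4\mu)}.
\]
The cell accepts $y$ with probability $2^{|y|-m}(1-\rho)^N$. The values of this probability at the two sizes differ by a factor of at most $2e+o(1)<6$. Let $\alpha$ be the larger one, and let $M=\lfloor1/(2\alpha)\rfloor$. Both $\alpha$ and $M$ depend on the rank. Among $M$ independent cells, the expected number that accept $y$ lies between $1/13$ and $1/2$.

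For $\theta\in[0,\pi/2]$, a function $g\sim\cD_\theta$ is defined from the following independent choices.
\begin{itemize}
\item There are $M$ cells $i$ of rank $k$, called \emph{parents}. A parent is \emph{active} at $x$ if it accepts $x$.
\item Each parent $i$ has $M$ cells $\ell$ of rank $m-k-1$, called its \emph{leaves}; we write $\ell\in i$. A leaf is \emph{active} at $x$ if it accepts $\bar x$.
\item Each leaf has a uniform bit $b_\ell$ and a \emph{secret} $\sigma_\ell$. The secret is $0$ with probability $\cos^2\theta$ and is otherwise uniform in $[m]$. We set $x_0=0$.
\end{itemize}
The function $g$ is a two-layer function. For $|x|\in\{k,k+1\}$, it has value $0$ if no parent is active and $1$ if at least two are. If $i$ is the only active parent, then
\[
g(x)=\begin{cases}1&\text{if no leaf of $i$ is active,}\\ b_\ell\oplus x_{\sigma_\ell}&\text{if $\ell$ is the only active leaf of $i$,}\\0&\text{if at least two leaves of $i$ are active.}\end{cases}
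\]

\begin{lemma}\label{lem:yesno}
Every $g\sim\cD_0$ is monotone. A random $g\sim\cD_{\pi/2}$ has a set of vertex-disjoint violated edges of expected size $\gtrsim\binom mk$.
\end{lemma}
\begin{proof}
As $x$ increases, the set of active parents grows and the set of active leaves shrinks. This gives the first statement, since under $\cD_0$ the value on a leaf is constant.

For the second, fix $x$ with $|x|=k$, an element $v\notin x$, a parent $i$ and a leaf $\ell\in i$. Let $x'=x\cup\{v\}$. Consider the following five independent events: $i$ is active at $x$; no other parent is active at $x'$; $\ell$ is active at $x'$; no other leaf of $i$ is active at $x$; and $(b_\ell,\sigma_\ell)=(1,v)$.

If all five occur, then both points select $i$ and $\ell$, and $(x,x')$ is violated. Either endpoint determines $i$, $\ell$ and $v$, so these edges are distinct and vertex-disjoint. Summing over $i,\ell,v$, each $x$ lies on such an edge with probability at least $(\frac1{13}\cdot\frac12)^2\cdot\frac{m-k}{2m}$.
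\end{proof}

The rest of the paper proves the following.

\begin{theorem}\label{thm:two}
Let $1\le q\le m$. The acceptance probabilities of any $q$-query quantum algorithm on $\cD_0$ and on $\cD_{\pi/2}$ differ by $O(L^3q^{5/3}/\sqrt m)$.
\end{theorem}

\section{New structural results about cells}\label{sec:cell}

In this section we fix one cell and one set $y$ of size $w$ or $w+1$. The $L^2$ space of the cell has a product Fourier basis with labels $(S,S_1,\dots,S_N)$, where $S$ belongs to the term and $S_r$ to clause $r$. The constant function $\vac$ has all labels empty.

Multiplication by the indicator that the cell accepts $y$ is the projection
\[
P=\Pc\Pt,\qquad \Pc=\prod_{r=1}^N(1-\Pi_r).
\]
Here $\Pt$ is $\Pi_{\bar y}$ acting on $T$, and $\Pi_r$ is $\Pi_y$ acting on $C_r$.

\begin{definition}
For a label $(S,S_1,\dots,S_N)$, put
\[
\nu=\#\{r:S_r\ne\emptyset\},\qquad\gamma=\max_r|S\cap S_r|,\qquad E=|S\cap y|.
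\]
The \emph{load} $\Lambda$ is $0$ for $\vac$, and is $\min\{m,\max\{1,\nu,\sqrt\gamma\}\}$ for every other label. We regard these quantities as diagonal operators, and put $W=\Lambda+\sqrt\alpha$.
\end{definition}

The load does not depend on $y$. The operator $E$ does, and it commutes with $\Pt$ and $\Pc$.

\subsection{A query changes the load slowly}

\begin{lemma}\label{lem:cell}
\begin{enumerate}
\item[(a)] For every $t\ge0$, we have $\|\one[\Lambda>t+L]\,P\,\one[\Lambda\le t]\|\le\eta$.
\item[(b)] $\|P\,\vac\|\le\sqrt\alpha$ and $\|\one[\Lambda>L]\,P\,\vac\|\le\eta\sqrt\alpha$.
\item[(c)] For every $\psi$, we have $\|E^{1/2}P\psi\|\lesssim L\|\Lambda\psi\|$.
\end{enumerate}
\end{lemma}

We first treat the term and the clauses separately. Let $\Delta=\sqrt\mu$.

\begin{claim}\label{clm:parts}
Let $t\ge0$, and let $\psi$ be a unit vector supported on labels with $\nu\le m$ and $\sqrt\gamma\le t$. Each of the following quantities is at most $\eta/10$:
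\begin{enumerate}
\item[(i)] $\|\one[\sqrt\gamma>t+\Delta]\,\Pt\psi\|$;
\item[(ii)] $\|\one[\sqrt\gamma>t+2\Delta]\,\Pc\psi\|$, if $\sqrt{pE}\le t+\Delta$ on the support of $\psi$;
\item[(iii)] $\|\Pc\psi\|$, if $\sqrt{pE}\ge t+\Delta$ on the support of $\psi$;
\item[(iv)] $\|\one[\nu>t+L]\,\Pc\,\one[\nu\le t]\|$.
\end{enumerate}
\end{claim}
\begin{proof}
(i) The operator $\Pt$ preserves $S_1,\dots,S_N$, so fix them. At most $m$ are nonempty. By Lemma~\ref{lem:resample} and a union bound, the squared norm is at most $me^{-\mu/4}$.

For the other parts, $\Pc$ preserves $S$, so fix $S$. Let $u=\rho^{-1/2}\Pi_r\chi_\emptyset$, a unit vector in the space of clause $r$. Under its squared amplitudes, $|S\cap S_r|$ is binomial with mean $pE$.

(ii) Let $H_r=\one[\sqrt{|S\cap S_r|}>t+2\Delta]$. It annihilates $\psi$ and commutes with the factors of $\Pc$ other than the $r$th. So the squared norm is at most $\sum_r\|H_r\Pi_r\psi\|^2$. Split $\psi$ according to whether $S_r$ is empty. Apply Fact~\ref{fact:tail} to the first part and Lemma~\ref{lem:resample} to the second. This gives
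\[
\|H_r\Pi_r\psi\|^2\le2e^{-\mu}\big(\rho+\|\one[S_r\ne\emptyset]\psi\|^2\big).
\]
The sum over $r$ is at most $2e^{-\mu}(\mu+m)$.

(iii) Let $\mathcal V$ be the span of the labels $S_r$ with $\sqrt{|S\cap S_r|}\le t$. By Fact~\ref{fact:tail}, the projection of $u$ onto $\mathcal V$ has squared norm at most $e^{-\mu}$. For $\xi=a\chi_\emptyset+\xi'\in\mathcal V$ with $\xi'\perp\chi_\emptyset$, we get
\[
\ip\xi{\Pi_r\xi}\ge|\ip u\xi|^2\ge\tfrac\rho2|a|^2-e^{-\mu}\|\xi'\|^2 .
\]
So the compression of $1-\Pi_r$ to $\mathcal V$ lies between $0$ and the diagonal operator with entry $1-\rho/2$ at $\chi_\emptyset$ and $1+e^{-\mu}$ elsewhere. Take the tensor product of these inequalities. Since $\psi\in\mathcal V^{\otimes N}$ and $\nu\le m$,
\[
\|\Pc\psi\|^2=\ip\psi{\Pc\psi}\le(1-\rho/2)^{N-m}(1+e^{-\mu})^m\lesssim e^{-\mu/2}.
\]

(iv) On the space of one clause, let $A$ act as $1$ on $\chi_\emptyset$ and as $2$ on its orthogonal complement. The plane spanned by $\chi_\emptyset$ and $u$ is invariant under $A$ and $\Pi_r$, and $A$ is a scalar on its complement. In this plane $1-\Pi_r$ projects onto a unit vector $u'$ with $|\ip{u'}{\chi_\emptyset}|^2=1-\rho$. Therefore
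\[
\|A(1-\Pi_r)A^{-1}\|^2=\|Au'\|^2\|A^{-1}u'\|^2=(1+3\rho)(1-\tfrac34\rho)\le1+\tfrac94\rho.
\]
Hence $\|2^\nu\Pc2^{-\nu}\|\le e^{9\mu/8}$, and the norm in (iv) is at most $2^{-L}e^{9\mu/8}\le e^{-\mu}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cell}]
(a) We may assume $t<m$, so the input has $\nu\le t$ and $\sqrt\gamma\le t$. By (i), up to an error of $\eta/10$, the operator $\Pt$ maps it to a vector with $\nu\le t$ and $\sqrt\gamma\le t+\Delta$. Split this vector according to $E$, and apply (ii) and (iii) with $t+\Delta$ in place of $t$. Together with (iv), they show that after $\Pc$ we have $\sqrt\gamma\le t+3\Delta$ and $\nu\le t+L$, up to a total error below $\eta$. Finally, $3\Delta\le L$.

(b) The squared norm of $P\,\vac$ is the acceptance probability. Its labels have $S\subseteq\bar y$ and $S_r\subseteq y$, so $\gamma=0$. After normalization, $\nu$ is binomial with mean $N\rho\le\mu$. Apply Fact~\ref{fact:tail}.

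(c) Since $E$ commutes with $P$ and $E\,\vac=0$, we may assume that $\Lambda\ge1$ on the support of $\psi$. On the part of $\psi$ where $\sqrt{pE}<\Lambda+2\Delta$ we have $\sqrt E\le3\mu\Lambda$, which suffices. On the remaining part, fix the value of $E$ and put $t=\sqrt{pE}-2\Delta$, so that $\Lambda\le t<m$. Apply (i), and then (iii) with $t+\Delta$ in place of $t$. They show that $P$ multiplies the norm of this part by at most $\eta$. This suffices because $E\le m$.
\end{proof}

Let $4L\le\beta\le m$ be a parameter. Let $h=h(\Lambda)$ be the diagonal operator that equals $0$ for $\Lambda\le\beta$, equals $1$ for $\Lambda\ge2\beta$, and is linear in $\Lambda$ in between.

\begin{corollary}\label{cor:cell}
For every $\psi$:
\begin{enumerate}
\item[(a)] $\|[h,P]\|\lesssim L/\beta$;
\item[(b)] $\|P\Lambda^2(1-P)\psi\|\lesssim L^2\|W\psi\|$;
\item[(c)] $\|\one[\Lambda\ge\beta-1]\,(1-P)\,\one[\Lambda\le\beta/2]\,\psi\|\lesssim\eta\|W\psi\|$.
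\end{enumerate}
\end{corollary}
\begin{proof}
Let $\Theta_j=\one[jL\le\Lambda<(j+1)L]$. By Lemma~\ref{lem:cell}(a) and self-adjointness, $\|\Theta_jP\Theta_{j'}\|\le\eta$ whenever $|j-j'|\ge2$. For a function $F$ of $\Lambda$, let $o_j$ be its oscillation on $[(j-1)L,(j+2)L]\cap[0,m]$. Subtracting a constant from $F$ shows that $\|\Theta_{j'}[F,P]\Theta_j\|\le2o_j$ when $|j-j'|\le1$. Thus
\[
\|[F,P]\psi\|\lesssim\Big(\sum_jo_j^2\|\Theta_j\psi\|^2\Big)^{1/2}+m^2\eta\,\|F\|\,\|\psi\|.
\]
Taking $F=h$ gives (a). Taking $F=\Lambda^2$ gives $\|[\Lambda^2,P]\psi\|\lesssim L\|(\Lambda+L)\psi\|$, which proves (b) for $\psi\perp\vac$. For $\psi=\vac$, part (b) follows from Lemma~\ref{lem:cell}(b). For (c), note that $\beta-1>\beta/2+L$. Use Lemma~\ref{lem:cell}(a) on the complement of $\vac$ and Lemma~\ref{lem:cell}(b) on $\vac$.
\end{proof}

\subsection{Inserting a variable into the term}

For $v\in[m]$, define $(R_v\psi)(T,C_1,\dots,C_N)=\psi(T\cup\{v\},C_1,\dots,C_N)$ and $D_v=1-R_v$. In the Fourier basis of the term,
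\begin{equation}\label{eq:R}
R_v\chi_S=\chi_S\ \text{ if }v\notin S,\qquad R_v\chi_S=-\chi_{S\setminus\{v\}}\ \text{ if }v\in S.
\end{equation}
So $R_v$ and $D_v$ have norm $O(1)$, leave the clause labels alone, and change the load by at most $1$.

\begin{lemma}\label{lem:R}
For every $\psi$:
\begin{enumerate}
\item[(a)] if $v\in y$ then $R_v$ commutes with $P$, and if $v\notin y$ then $R_vP=0$;
\item[(b)] $\sum_{v\notin y}\|PR_v\psi\|^2\le\|\psi\|^2$;
\item[(c)] $\sum_{v\in y}\|D_v\psi\|^2\lesssim\|E^{1/2}\psi\|^2$ and $\sum_{v\in y}\|(1+E)^{-1/2}D_v\psi\|^2\lesssim\|\psi\|^2$;
\item[(d)] $\sum_v\|[R_v,h]\psi\|^2\le\beta^{-2}\|\psi\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate from the definition of acceptance. For (b), $\|PR_v\psi\|^2$ is at most the integral of $|\psi|^2$ over the event $T\setminus y=\{v\}$, and these events are disjoint.

By (\ref{eq:R}), $D_v=D_v\one[v\in S]$, and $\sum_{v\in y}\one[v\in S]=E$. This gives the first bound in (c). The operator $D_v$ keeps $E$ fixed or lowers it by one, so $(1+E)^{-1/2}D_v(1+E)^{1/2}$ has norm $O(1)$. The second bound follows.

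For (d), $[R_v,h]$ annihilates labels with $v\notin S$. On the others it removes $v$ from $S$, which is injective, and multiplies by the change in $h$, up to sign. That change is at most $\beta^{-1}$ times the change in $\sqrt\gamma$. Fix a label and an index $r$ attaining $\gamma$. Only the $\gamma$ elements of $S\cap S_r$ can change $\sqrt\gamma$, each by at most $1/\sqrt\gamma$. So the squared changes sum to at most $1$.
\end{proof}

\section{Tools for many cells}\label{sec:many}

\subsection{The input in superposition}

The \emph{input space} is the tensor product of the $L^2$ spaces of all cells and all bits $b_\ell$, together with a register with basis $\ket0,\dots,\ket m$ for each secret. Let
\[
\Omega_\theta=\vac\otimes\bigotimes_\ell\Big(\cos\theta\,\ket0+\frac{\sin\theta}{\sqrt m}\sum_{v\in[m]}\ket v\Big),
\]
where $\vac$ now denotes the constant function of all cells and bits. Let $O_x$ be multiplication by $(-1)^{g(x)}$, let $O_\star=1$, and let $O=\sum_x\ket x\bra x\otimes O_x$. Running an algorithm with the query operator $O$ and the input state $\Omega_\theta$ reproduces its acceptance probability on $\cD_\theta$.

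Let $X_\ell$ flip the bit $b_\ell$, let $Z_\ell=(-1)^{b_\ell}$, and let $J_\ell=(1-X_\ell)/2$. Then $X_\ell$ and $Z_\ell$ anticommute, and $J_\ell\,\vac=0$. Define
\[
\cL=\sum_i\Lambda_i^2+\sum_\ell\Lambda_\ell^2,\qquad\cJ=\sum_\ell J_\ell,\qquad Q=q^2L^4,\qquad\tn\psi^2=\ip\psi{(1+\cL/Q+\cJ/q)\psi}.
\]
The norm $\tn\cdot$ is Hilbertian, and its square is additive over the values of the query register. By Cauchy--Schwarz, it suffices to prove each bilinear estimate below for a fixed query $x$. We may assume $|x|\in\{k,k+1\}$, since otherwise $O_x=\pm1$. The operators $P$ and $E$ of a parent then refer to $y=x$, and those of a leaf to $y=\bar x$.

\subsection{A commutator formula}

Consider systems $c$ on disjoint registers. Each has a projection $P_c$, on whose range we call it active, and a Hermitian unitary $V_c$ that commutes with $P_c$. Fix signs $\omega_0,\omega_2$. Let $U$ act as $\omega_0$ where no system is active, as $V_c$ where $c$ alone is active, and as $\omega_2$ where at least two are active.

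Let $I_c$ project onto the subspace where $c$ alone is active. Let $U^c$ be defined like $U$ but with system $c$ deleted, and put $K_c=U-U^c$.

\begin{lemma}\label{lem:comm}
We have $K_c=K_cP_c=P_cK_c$ and $\sum_cK_c^2\preceq8$. If $B$ commutes with $P_{c'}$ and $V_{c'}$ for all $c'\neq c$, then
\[
[U,B]=I_c[V_c,B]I_c+K_cB(1-P_c)-(1-P_c)BK_c.
\]
\end{lemma}
\begin{proof}
The operator $K_c$ is Hermitian of norm at most $2$. It vanishes unless $c$ is active and at most one other system is. This gives the first sentence.

Next, $B$ commutes with $U^c$, so $[U,B]=[K_c,B]$. The last two terms of the formula are the off-diagonal blocks of $[K_c,B]$ with respect to $P_c$, and the inactive diagonal block is zero. Finally, $K_c=I_c(V_c-\omega_0)+P_cY$ for an operator $Y$ built from the $P_{c'}$ and $V_{c'}$ with $c'\ne c$. Hence $P_c[K_c,B]P_c=I_c[V_c,B]I_c$.
\end{proof}

We use the lemma at two levels. The operator $O_x$ has this form, where system $i$ is a parent together with all its leaves, and $(\omega_0,\omega_2)=(1,-1)$. Each $V_i$ again has this form, over the leaves $\ell\in i$, with $(\omega_0,\omega_2)=(-1,1)$ and $V_\ell=Z_\ell(-1)^{x_{\sigma_\ell}}$.

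Write $\psi^i=I_i\psi$. Sums over $i,\ell$ always range over $\ell\in i$. The projections $I_i$ are mutually orthogonal and commute with all operators on leaves, and $M\alpha\le1/2$. Therefore
\begin{equation}\label{eq:sums}
\sum_i\|K_i\psi\|^2+\sum_{i,\ell}\|K_\ell\psi^i\|^2\lesssim\|\psi\|^2,\qquad
\sum_i\|W_i\psi\|^2+\sum_{i,\ell}\|W_\ell\psi^i\|^2\lesssim\ip\psi{(1+\cL)\psi}.
\end{equation}

\subsection{Reachable states have small total load}

\begin{lemma}\label{lem:reach}
Start from $\Omega_\theta$ and any unit vector on the algorithm's registers. Let $\psi$ be obtained by at most $2q$ applications of $O$, interleaved with contractions that act on the algorithm's registers. Then $\tn\psi\lesssim1$.
\end{lemma}
\begin{proof}
Each $O_x$ is a sum of terms that contain at most one $Z_\ell$ and whose other factors commute with $\cJ$. So $\cJ\le2q$ on the support of $\psi$.

Put $a(\psi)=\|(1+\cL)^{1/2}\psi\|$. Apply Lemma~\ref{lem:comm} to the parents with $B=\Lambda_i^2+\sum_{\ell\in i}\Lambda_\ell^2$, and then to the leaves with $B=\Lambda_\ell^2$. Each $V_c$ commutes with $\Lambda_c$, so only off-diagonal blocks remain:
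\begin{align*}
\ip\varphi{[O_x,\cL]\psi}={}&\sum_i\Big(\ip{K_i\varphi}{\Lambda_i^2(1-P_i)\psi}-\ip{\Lambda_i^2(1-P_i)\varphi}{K_i\psi}\Big)\\
&+\sum_{i,\ell}\Big(\ip{K_\ell\varphi^i}{\Lambda_\ell^2(1-P_\ell)\psi^i}-\ip{\Lambda_\ell^2(1-P_\ell)\varphi^i}{K_\ell\psi^i}\Big).
\end{align*}
By Corollary~\ref{cor:cell}(b), (\ref{eq:sums}) and Cauchy--Schwarz,
\[
|\ip\varphi{[O,\cL]\psi}|\lesssim L^2\big(\|\varphi\|\,a(\psi)+\|\psi\|\,a(\varphi)\big).
\]
For $\varphi=O\psi$ the left side is $|a(O\psi)^2-a(\psi)^2|$. Hence $a(O\psi)\le a(\psi)+O(L^2)$ when $\|\psi\|\le1$. Contractions on the algorithm's registers do not increase $a$, and initially $a=1$. Thus $a(\psi)^2\lesssim q^2L^4=Q$.
\end{proof}

\section{Detailed analysis of the lower bound}\label{sec:main}

Set $\beta=q^{2/3}L^2$. For $1\le q\le m$ and large $m$, this satisfies $4L\le\beta\le m$.

\subsection{The operator}

Fix a leaf $\ell\in i$. We write $P,E,\Lambda,W,h,R_v,D_v,X,Z,J$ for the operators of this leaf, and $P',E',R_v',D_v'$ for those of its parent. For operators $B_1,\dots,B_m$ that do not act on the register of $\sigma_\ell$, let
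\begin{equation}\label{eq:Phi}
\Phi[B_v]=\frac1{\sqrt m}\sum_{v\in[m]}\ket v\bra0_{\sigma_\ell}\otimes B_v,
\qquad\text{so that}\qquad
\|\Phi[B_v]\psi\|^2\le\frac1m\sum_v\|B_v\psi\|^2.
\end{equation}
Define $\Gamma_\ell=\Phi[\Gamma_{\ell,v}]$, where
\begin{align}
\Gamma_{\ell,v}&=R_v+X\big(D_v(1-h)+R'_vh\big)\label{eq:G1}\\
&=1-2JD_v-X(D_v-R'_v)h.\label{eq:G2}
\end{align}
Finally, put $\Gamma=\sum_\ell\Gamma_\ell$ and $G=\Gamma-\Gamma^\dagger$. None of these operators depends on the query $x$.

\begin{lemma}\label{lem:flow}
$G\,\Omega_\theta=\frac d{d\theta}\Omega_\theta$.
\end{lemma}
\begin{proof}
Since $D_v$ and $h$ annihilate $\vac$, we have $\Gamma_{\ell,v}\vac=\vac$ by (\ref{eq:G2}). Also $J\,\vac=0$. The vector $(D_v-R_v')^\dagger\vac$ has all clause labels empty, so the load of $\ell$ is at most $1$ on it and $h$ annihilates it. Hence $\Gamma_{\ell,v}^\dagger\vac=\vac$ as well.

So, on $\Omega_\theta$, the operator $\Gamma_\ell-\Gamma_\ell^\dagger$ replaces the factor for $\sigma_\ell$ by $-\sin\theta\,\ket0+\frac{\cos\theta}{\sqrt m}\sum_v\ket v$. This is the derivative of that factor.
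\end{proof}

\subsection{Key property of the operator}

\begin{lemma}\label{lem:key}
Let $\delta=L^3q^{2/3}/\sqrt m$. For all $\varphi$ and $\psi$,
\[
|\ip\varphi{[O,\Gamma]\psi}|\lesssim\delta\,\big(\tn\varphi+\tn{O\varphi}\big)\,\tn\psi .
\]
\end{lemma}

Fix $x$. Apply Lemma~\ref{lem:comm} to the parents with $B=\sum_{\ell\in i}\Gamma_\ell$, and then to the leaves with $B=\Gamma_\ell$. This gives $\ip\varphi{[O_x,\Gamma]\psi}=\Sigma_1+\Sigma_2+\Sigma_3$, where
\begin{align*}
\Sigma_1&=\sum_{i,\ell}\Big(\ip{K_i\varphi}{\Gamma_\ell(1-P_i)\psi}-\ip{(1-P_i)\varphi}{\Gamma_\ell K_i\psi}\Big),\\
\Sigma_2&=\sum_{i,\ell}\ip{I_\ell\varphi^i}{[V_\ell,\Gamma_\ell]\,I_\ell\psi^i},\\
\Sigma_3&=\sum_{i,\ell}\Big(\ip{K_\ell\varphi^i}{\Gamma_\ell(1-P_\ell)\psi^i}-\ip{(1-P_\ell)\varphi^i}{\Gamma_\ell K_\ell\psi^i}\Big).
\end{align*}
The lemma follows from the next three claims. When applying Lemma~\ref{lem:R}, recall that $v\in y$ means $x_v=1$ for a parent and $x_v=0$ for a leaf.

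\begin{claim}[Entering or leaving a parent]
$|\Sigma_1|\lesssim\delta\,(\tn\varphi+\tn{O_x\varphi})\,\tn\psi$.
\end{claim}
\begin{proof}
In (\ref{eq:G1}), only $R'_v$ can fail to commute with $P'$. By Lemma~\ref{lem:R}(a),
\[
(1-P')\Gamma_\ell P'=0\qquad\text{and}\qquad P'\Gamma_\ell(1-P')=\sqrt h\;\Phi[(1-x_v)XP'R'_v]\;\sqrt h.
\]
By Lemma~\ref{lem:R}(b) and (\ref{eq:Phi}), the middle factor has norm at most $m^{-1/2}$. Hence
\[
|\Sigma_1|\le m^{-1/2}\sum_{i,\ell}\|\sqrt{h_\ell}\,K_i\varphi\|\,\|\sqrt{h_\ell}\,\psi\|.
\]
Now $K_i=O_x-O_x^i$, where $O^i_x$ is a unitary that does not act on the leaves of $i$. So $\|\sqrt{h_\ell}K_i\varphi\|\le\|\sqrt{h_\ell}O_x\varphi\|+\|\sqrt{h_\ell}\varphi\|$. Also $\sum_\ell h_\ell\preceq\cL/\beta^2$. Cauchy--Schwarz gives the claim, because $Q/\beta^2=q^{2/3}$.
\end{proof}

\begin{claim}[Reading the value]
$|\Sigma_2|\lesssim\delta\,\|\varphi\|\,\|\psi\|$.
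\end{claim}
\begin{proof}
Let $\xi=I_\ell\varphi^i$ and $\xi'=I_\ell\psi^i$. Both lie in the ranges of $P$ and $P'$. We have $[V_\ell,\Gamma_\ell]=\Phi[B_v]$ with $B_v=(-1)^{x_v}Z\Gamma_{\ell,v}-\Gamma_{\ell,v}Z$. We compute $B_v$ from (\ref{eq:G1}), using that $X$ and $Z$ anticommute.
\begin{itemize}
\item If $x_v=1$, then $B_v=-2ZR_v$. This annihilates $\xi'$, since $R_vP=0$.
\item If $x_v=0$, then $B_v=2ZX(D_v(1-h)+R'_vh)$. The second summand annihilates $\xi'$, since $R'_vP'=0$.
\end{itemize}
For $x_v=0$ the operator $D_v$ commutes with $P$, and $\xi=P\xi$. So the term of $\Sigma_2$ equals
\[
2\,\ip\xi{\Phi[(1-x_v)ZXD_v]\,P(1-h)\xi'}.
\]
By Lemma~\ref{lem:R}(c) and Lemma~\ref{lem:cell}(c), its absolute value is
\[
\lesssim m^{-1/2}\|\xi\|\,\|E^{1/2}P(1-h)\xi'\|\lesssim m^{-1/2}L\,\|\xi\|\,\|\Lambda(1-h)\xi'\|\le2m^{-1/2}L\beta\,\|\xi\|\,\|\xi'\|.
\]
The projections $I_\ell I_i$ are mutually orthogonal, and $L\beta/\sqrt m=\delta$. Sum over $i,\ell$.
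\end{proof}

\begin{claim}[Entering or leaving a leaf]
$|\Sigma_3|\lesssim\delta\,\tn\varphi\,\tn\psi$.
\end{claim}
\begin{proof}
All vectors to which $\Gamma_\ell$ is applied here lie in the range of $P'$. Put $\tilde D_v=D_v$ if $x_v=0$, and $\tilde D_v=D'_v$ if $x_v=1$. In both cases $\tilde D_v$ commutes with $P$. On the range of $P'$ we have $D_v-R'_v=\tilde D_v-x_vR_v$. Let
\[
H_v=X(\tilde D_v-x_vR_v)h.
\]
By (\ref{eq:G2}) and Lemma~\ref{lem:R}(a), on the range of $P'$,
\begin{equation}\label{eq:blocks}
P\Gamma_{\ell,v}(1-P)=2x_vJPR_v-PH_v(1-P),\qquad(1-P)\Gamma_{\ell,v}P=-(1-P)H_vP.
\end{equation}

\emph{The term containing $J$.} By Lemma~\ref{lem:R}(b) and (\ref{eq:sums}), its contribution to $\Sigma_3$ is at most
\[
2m^{-1/2}\sum_{i,\ell}\|K_\ell\varphi^i\|\,\|J_\ell\psi^i\|\lesssim\sqrt{q/m}\;\|\varphi\|\,\tn\psi .
\]

\emph{The terms containing $H_v$, for one leaf.} Let $F=(1+E+E')^{1/2}$. It commutes with $P$ and $h$. We show that for every $\zeta$ and every $\xi$ in the range of $P$,
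\begin{multline}\label{eq:oneleaf}
|\ip\xi{\Phi[H_v](1-P)\zeta}|+|\ip{(1-P)\zeta}{\Phi[H_v]\xi}|\\
\lesssim\frac1{\sqrt m}\Big(\|\xi\|+\frac L\beta\|F\xi\|\Big)\frac{\|\Lambda\zeta\|}\beta+\eta\,\|\xi\|\,\|W\zeta\|.
\end{multline}
Write $\zeta=\zeta_0+\zeta_1$ with $\zeta_0=\one[\Lambda\le\beta/2]\zeta$. Each $H_v$ has norm $O(1)$ and is unchanged by multiplication with $\one[\Lambda\ge\beta-1]$ on either side. So by Corollary~\ref{cor:cell}(c), the contribution of $\zeta_0$ is $\lesssim\eta\|\xi\|\|W\zeta\|$.

For the other part we have $\|\zeta_1\|\le2\|\Lambda\zeta\|/\beta$. Since $R_vP=0$ when $x_v=1$,
\begin{align*}
PH_v(1-P)&=X\tilde D_v\,Ph(1-P)-x_vXPR_v\,h(1-P),\\
(1-P)H_vP&=X\tilde D_v\,(1-P)hP-x_vX(1-P)[R_v,h]P.
\end{align*}
By Lemma~\ref{lem:R}(b) and (d), the second summand in each line contributes $\lesssim m^{-1/2}\|\xi\|\|\zeta_1\|$.

For the first summands, Lemma~\ref{lem:R}(c), applied to both the leaf and the parent, gives
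\[
\|F^{-1}\Phi[X\tilde D_v]\|\lesssim m^{-1/2}\qquad\text{and}\qquad\|\Phi[X\tilde D_v]F^{-1}\|\lesssim m^{-1/2}.
\]
By Corollary~\ref{cor:cell}(a), the operators $Ph(1-P)$ and $(1-P)hP$ have norm $\lesssim L/\beta$, and they commute with $F$. So the first summands contribute $\lesssim m^{-1/2}(L/\beta)\|F\xi\|\|\zeta_1\|$. This proves (\ref{eq:oneleaf}).

\emph{Summing over leaves.} Apply (\ref{eq:oneleaf}) with $(\xi,\zeta)=(K_\ell\varphi^i,\psi^i)$, and again with $\varphi$ and $\psi$ exchanged. The two cases are symmetric, so we treat the first. By (\ref{eq:sums}),
\[
\sum_{i,\ell}\|\xi\|^2\lesssim\|\varphi\|^2\qquad\text{and}\qquad\sum_{i,\ell}\|\Lambda\zeta\|^2\le\sum_{i,\ell}\|W\zeta\|^2\lesssim Q\tn\psi^2 .
\]
The operators $E_i$ and $E_\ell$ commute with $I_i$ and $K_\ell$. Using Lemma~\ref{lem:comm} and then Lemma~\ref{lem:cell}(c),
\[
\sum_{i,\ell}\|F\xi\|^2\lesssim\|\varphi\|^2+\sum_i\|E_i^{1/2}P_i\varphi\|^2+\sum_\ell\|E_\ell^{1/2}P_\ell\varphi\|^2\lesssim L^2Q\,\tn\varphi^2 .
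\]
By Cauchy--Schwarz, the terms containing $H_v$ contribute at most a constant times
\[
\Big(\frac1{\sqrt m}\Big(\frac{\sqrt Q}\beta+\frac{L^2Q}{\beta^2}\Big)+\eta\sqrt Q\Big)\tn\varphi\,\tn\psi .
\]
Since $\sqrt Q/\beta=q^{1/3}$ and $Q/\beta^2=q^{2/3}$, this is $\lesssim\delta\,\tn\varphi\,\tn\psi$.
\end{proof}

\subsection{Final analysis}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $\mathcal U=U_qO\cdots U_1OU_0$ be the algorithm and $\Pi$ its accepting projection. Let $\psi=\mathcal U\,\Omega_\theta$, suppressing the algorithm's initial state, and let $\acc(\theta)=\|\Pi\psi\|^2$.

By Lemma~\ref{lem:flow}, $d\psi/d\theta=\mathcal UG\,\Omega_\theta$. The operator $G$ commutes with every $U_j$. Moving it to the left through the $q$ queries gives
\[
\acc'(\theta)=2\,\mathrm{Re}\,\ip{\Pi\psi}{G\psi}+2\,\mathrm{Re}\sum_{j=1}^q\ip{\varphi_j}{[O,G]\psi_j}.
\]
Here $\psi_j$ is the state just before the $j$th query, and $\varphi_j$ is $\Pi\psi$ evolved backwards to just after that query. The first term is zero, because $G$ is skew-Hermitian and commutes with $\Pi$.

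Lemma~\ref{lem:reach} applies to $\psi_j$, $O\psi_j$, $\varphi_j$ and $O\varphi_j$. Moreover, $|\ip{\varphi_j}{[O,\Gamma^\dagger]\psi_j}|=|\ip{\psi_j}{[O,\Gamma]\varphi_j}|$. So by Lemma~\ref{lem:key}, each summand is $O(\delta)$. Thus $|\acc'(\theta)|\lesssim q\delta=L^3q^{5/3}/\sqrt m$ for every $\theta$. Integrate from $0$ to $\pi/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:embed} and~\ref{lem:yesno}, $f_g$ is always monotone for $g\sim\cD_0$. For $g\sim\cD_{\pi/2}$, its expected distance from monotone is at least an absolute constant $c>0$. Put $\eps_0=c/2$. Since the distance is at most $1/2$, it exceeds $\eps_0$ with probability at least $c$.

Take a tester for distance $\eps_0$ and reduce its error to $c/4$ by a constant number of repetitions. Let $q$ be the resulting number of queries. Run it on $f_g$. It accepts with probability at least $1-c/4$ under $\cD_0$, and at most $1-3c/4$ under $\cD_{\pi/2}$.

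For each fixed choice of the maps in Lemma~\ref{lem:embed}, this is a $q$-query algorithm with access to $g$. By Theorem~\ref{thm:two}, either $q>m$ or $L^3q^{5/3}\gtrsim\sqrt m$. In both cases
\[
q\gtrsim m^{3/10}L^{-9/5}\gtrsim n^{3/20}/\log^4n.\qedhere
\]
\end{proof}

\end{document}
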